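\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[small]{titlesec}
\usepackage{theorem,amsmath,amssymb}
\theoremstyle{change}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\GG}{{\mathbf G}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\epsilon}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\PGSp}{{\rm PGSp}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\K}[1]{{\rm K}(#1)}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}}
\newenvironment{proof}{\vspace{1ex}\noindent\emph{Proof.}\hspace{0.5em}}{\qed\vspace{2ex}}
\newenvironment{bsmallmatrix}{\left[\begin{smallmatrix}}{\end{smallmatrix}\right]}
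\newtheorem{lemma}{Lemma.}[section]
\newtheorem{theorem}[lemma]{Theorem.}
\newtheorem{corollary}[lemma]{Corollary.}
\newtheorem{proposition}[lemma]{Proposition.}

\begin{document}

\begin{center}
{\bf\Large Paramodular newvectors for $\GSp_4$ and quantum unique ergodicity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove quantum unique ergodicity, with a power saving, for paramodular newforms on $\GSp_4$ of powerful level. The mass of any newform of level $N$, pushed forward to $\Sp_4(\Z)\bs\Sp_4(\R)$, is equidistributed with error $(N/N_0)^{-\delta}$ up to a logarithm, where $N_0$ is the radical of $N$. The result is unconditional and allows every archimedean type. In particular it applies to holomorphic Siegel newforms of degree $2$, whether or not they are lifts.

The levels $p^n$, $n\ge2$, are covered uniformly in $p$ and $n$. Thus the newforms with simple supercuspidal components, which by work of Pitale, Saha and Schmidt take values as large as $N^{1/2-\eps}$ on a fixed compact set, still have equidistributed mass. The proof uses neither bounds for $L$-functions nor measure rigidity.
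\end{abstract}

\section{Introduction}
\subsection{Motivation}
Two basic analytic questions about a cusp form are how large it can be and how its mass is distributed. For $\GL_2$, the mass of a Hecke eigenform equidistributes as the eigenvalue \cite{Lin,So} or the weight \cite{HS} grows. The analogous statement in the level aspect was conjectured by Kowalski, Michel and VanderKam \cite{KMV}. For holomorphic newforms it was proved by Nelson \cite{N1} for squarefree level and by Nelson, Pitale and Saha \cite{NPS} in general; see \cite{Hu,N2} for extensions. A surprising feature of \cite{NPS} is a saving of $(N/N_0)^{-\delta}$, where $N_0$ is the largest squarefree divisor of the level $N$. It is obtained from the triple product formula.

For Siegel modular forms there is no such formula, and the Fourier coefficients are not multiplicative. Mass equidistribution in the weight aspect was conjectured by Cogdell and Luo \cite{CL}, and J\"a\"asaari, Lester and Saha \cite{JLS} proved it for Saito--Kurokawa lifts under the Generalized Riemann Hypothesis. The ergodic method does reach groups of higher rank \cite{SV}. However, it gives no rate, and it requires limit measures that are invariant under a fixed flow.

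On $\GSp_4$, the natural setting for the level aspect is the paramodular newform theory of Roberts and Schmidt \cite{RS}. Pitale, Saha and Schmidt \cite{PSS} studied these newforms analytically when the ramified components are simple supercuspidal, and found that they take very large values on a fixed compact set. One is led to ask whether their mass concentrates as well. We show that it does not, and more generally that the power saving of \cite{NPS} holds for all paramodular newforms.

\subsection{Mass equidistribution for paramodular newforms}
Let $X=\PGSp_4(\Q)\bs\PGSp_4(\A)$, with its invariant probability measure. Its quotient by $\GSp_4(\hat\Z)$ is $X_1=\Sp_4(\Z)\bs\Sp_4(\R)$. Let $\pi\simeq\otimes_v\pi_v$ be an irreducible cuspidal automorphic representation of $\GSp_4(\A)$ with trivial central character. A unit vector $\phi\simeq\otimes_v\phi_v$ in $\pi$ is a \emph{paramodular newform of level $N=\prod p^{m_p}$} if $\phi_\infty$ is smooth, each $\phi_p$ is fixed by the paramodular group $\K{p^{m_p}}$, and $\pi_p$ has no non-zero paramodular vector of smaller level. We put
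$$
 \mu_\phi(\Psi)=\int_X|\phi|^2\,\Psi,\qquad t_\phi=3+\|\nabla\phi\|_2 .
$$
Here $\nabla\phi$ is the vector of derivatives of $\phi$ along a fixed basis of the Lie algebra of $\Sp_4(\R)$. The number $t_\phi$ depends only on $\phi_\infty$, and plays the role of the weight or the spectral parameter. We write $\|\Psi\|_{C^6}$ for the sum of the sup-norms of the derivatives of $\Psi$ of order at most $6$.

\begin{theorem}\label{t:main}
There is an absolute constant $\delta>0$ with the following property. For every paramodular newform $\phi$ of level $N$ and every smooth function $\Psi$ on $X_1$ with $\|\Psi\|_{C^6}<\infty$,
$$
 \Big|\mu_\phi(\Psi)-\int_{X_1}\Psi\Big|\ll\|\Psi\|_{C^6}\,\log(Nt_\phi)\,(N/N_0)^{-\delta},\qquad N_0=\prod_{p\mid N}p.
$$
The implied constant is absolute.
\end{theorem}

The representation $\pi$ need not be generic or tempered. If $N$ is \emph{powerful}, meaning that $p\mid N$ implies $p^2\mid N$, then $N/N_0\ge N^{1/2}$ and we save a power of the level. We have not tried to optimize $\delta$. The theorem says nothing for squarefree $N$, or when the level is fixed and the weight grows, and our method does not settle these cases.

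\subsection{Holomorphic Siegel cusp forms}
Let $F$ be a Siegel cusp form of degree $2$ and weight $k$ for the paramodular group $\K N\subset\Sp_4(\Q)$. We call $F$ a newform if its adelization is a multiple of a paramodular newform of level $N$. On the Siegel half space ${\mathbb H}_2$, the function $|F(Z)|^2(\det{\rm Im}\,Z)^k$ is invariant under $\Gamma_N=\K N\cap\Sp_4(\Z)$. Let $d\mu$ be the invariant measure that gives $\Sp_4(\Z)\bs{\mathbb H}_2$ volume $1$.

\begin{corollary}\label{c:siegel}
Let $F$ run through newforms of weight $k$ and level $N$ with $(N/N_0)^{\delta}/\log(3Nk)\to\infty$. For example, let $k$ be fixed and let $N\to\infty$ through powerful integers. Then, for every bounded continuous function $\Psi$ on $\Sp_4(\Z)\bs{\mathbb H}_2$,
$$
 \frac{\int_{\Gamma_N\bs{\mathbb H}_2}\Psi(Z)\,|F(Z)|^2(\det{\rm Im}\,Z)^k\,d\mu}{\int_{\Gamma_N\bs{\mathbb H}_2}|F(Z)|^2(\det{\rm Im}\,Z)^k\,d\mu}\longrightarrow\int_{\Sp_4(\Z)\bs{\mathbb H}_2}\Psi\,d\mu .
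$$
\end{corollary}

To our knowledge, this is the first mass equidistribution theorem for individual holomorphic Siegel eigenforms that are not lifts.

\subsection{Simple supercuspidals and large values}
Fix a generic discrete series representation $\pi_\infty$ and a lowest weight vector $\phi_\infty$ in it, as in \cite[Thm.~1.1]{PSS}. Let $\mathfrak F$ be the infinite family of globally generic paramodular newforms with this archimedean component whose ramified components are all simple supercuspidal. Their levels satisfy $N=N_0^5$. Let $U_0$ be the unipotent radical of the Borel subgroup.

\begin{corollary}\label{c:large}
For $\phi\in\mathfrak F$ of level $N$ we have both
$$
 \sup_{U_0(\Q)\bs U_0(\A)}|\phi|\gg_{\pi_\infty,\eps}N^{1/2-\eps}\qquad\text{and}\qquad\mu_\phi(\Psi)=\int_{X_1}\Psi+O_{\pi_\infty}\big(\|\Psi\|_{C^6}N^{-\delta/2}\big).
$$
\end{corollary}

The first assertion is the cited theorem of \cite{PSS}, and the second is a special case of Theorem \ref{t:main}.

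\subsection{Local results and the method of proof}
Let $\Psi$ have mean zero, and suppose for simplicity that $N=p^m$ with $p$ large. The paramodular group contains a long root subgroup with entries in $p^{-1}\Z_p$, so we may replace $\Psi$ by its average over this subgroup. After a translation, this average is a function $\Phi$ of a lattice and a point of $\PP^3(\F_p)$. Its mean square is $O(p^{-1})$. We must therefore show that $\phi$ cannot concentrate on about $p^2$ of the $p^3$ points.

Our main local result, Proposition \ref{p:planes}, says that for $m\ge3$ the mass of a newvector is dominated by a mixture of uniform measures on \emph{planes} in $\PP^3(\F_p)$. To prove it we split the newvector into eigenvectors of unipotent subgroups. This replaces, for an arbitrary representation, the expansion into minimal vectors in \cite{PSS}. The use of such localized vectors and of their extra invariance follows \cite{N2,HNS,NV}. Since distinct planes have small intersection, an $L^2$-argument in the manner of C\'ordoba \cite{Co} leaves only the possibility that the mixture concentrates on very few planes. For $m=2$, either the same domination holds, or there is a restriction estimate of Stein--Tomas type (compare \cite{MT}) that suffices by itself.

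Concentration on few planes, and escape of mass, are excluded using Hecke operators at other primes. We amplify as in \cite{BL,SV}, with an amplifier of the kind used in \cite{BP}. Amplification fails when the relevant Hecke returns lie in a parabolic subgroup. There we adapt the idea behind Soundararajan's proof of non-escape of mass \cite{So}, which was extended to hyperbolic $4$-manifolds in \cite{dFS}.

\subsection{Structure of the paper}
Sect.~\ref{s:new} contains the two inequalities for newvectors. Sect.~\ref{s:hecke} collects what we need about matrix coefficients and Hecke operators. In Sect.~\ref{s:global} we prove the non-concentration estimates and then Theorem \ref{t:main} and Corollary \ref{c:siegel}.

\section{Paramodular newvectors}\label{s:new}
\subsection{Basic local notations}
In Sects.~\ref{s:new} and \ref{s:hecke} we work over $\Q_p$, and implied constants are absolute. Let $e_1,\dots,e_4$ be the standard basis. We use the symplectic form whose only non-zero values on pairs $e_i,e_j$ with $i<j$ are $\langle e_1,e_4\rangle=\langle e_2,e_3\rangle=1$. Let $G=\GSp_4(\Q_p)$ and $K_p=\GSp_4(\Z_p)$, and let $\Gamma(p^m)\subset K_p$ be the principal congruence subgroup. Compact groups carry their Haar probability measures. The paramodular group is
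$$
 \K{p^m}=\Big\{g\in G\cap\begin{bsmallmatrix}\Z_p&\Z_p&\Z_p&p^{-m}\Z_p\\p^m\Z_p&\Z_p&\Z_p&\Z_p\\p^m\Z_p&\Z_p&\Z_p&\Z_p\\p^m\Z_p&p^m\Z_p&p^m\Z_p&\Z_p\end{bsmallmatrix}:\ \det g\in\Z_p^\times\Big\}.
$$
We put
$$
 u(a,b)=\begin{bsmallmatrix}1&a&b\\&1&&b\\&&1&-a\\&&&1\end{bsmallmatrix},\qquad z(c)=\begin{bsmallmatrix}1&&&c\\&1\\&&1\\&&&1\end{bsmallmatrix},\qquad\eta_j={\rm diag}(p^j,1,1,p^{-j}).
$$
For a positive integer $d$ let $\PP(d)=\PP^3(\Z/d\Z)$. We write $w\perp w'$ if $\langle w,w'\rangle\equiv0\bmod d$. The group $K_p$ acts transitively on $\PP(p^j)$, and $Q(p^j)$ denotes the stabilizer of the point $[e_4]$.

\begin{lemma}\label{l:Qinv}
Left multiplication by $Q(p^j)$ permutes the cosets $\eta_jz(c)K_p$, $c\in p^{-j}\Z_p/\Z_p$.
\end{lemma}
\begin{proof}
For primitive $w\in\Z_p^4$ put ${\mathfrak l}(w)=p^{-j}\Z_pw+\{x\in\Z_p^4:\langle x,w\rangle\in p^j\Z_p\}$. Then $\eta_jz(c)\Z_p^4={\mathfrak l}(e_4+p^{2j}ce_1)$. The lattice ${\mathfrak l}(w)$ is unchanged if we multiply $w$ by a unit, or add to it $p^jx$ with $x\in\Z_p^4$ and $\langle x,w\rangle\in p^j\Z_p$. So our cosets correspond exactly to the lattices ${\mathfrak l}(w)$ with $[w]=[e_4]$ in $\PP(p^j)$. Finally, $k\,{\mathfrak l}(w)={\mathfrak l}(kw)$ for $k\in K_p$.
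\end{proof}

For the rest of this section, $\pi$ is an irreducible, admissible, unitary representation of $G$ with trivial central character and minimal paramodular level $p^m$, where $m\ge2$. By \cite[Thm.~7.5.1]{RS}, the space of $\K{p^m}$-fixed vectors is one-dimensional. Let $v_{\rm new}$ be a unit vector in it, and set
\begin{equation}\label{e:shift}
 j=\max(1,\lfloor m/3\rfloor),\qquad v=\eta_jv_{\rm new},\qquad K'=\eta_j\K{p^m}\eta_j^{-1}.
\end{equation}
Thus $v$ spans the space of $K'$-fixed vectors. If $m=2$, then $K'$ consists of the elements of $K_p$ that preserve each of $E={\rm span}(e_1,e_4)$ and $E'={\rm span}(e_2,e_3)$ modulo $p$.

We say that $\pi$ is \emph{of the second kind} if $m=2$ and the span of $K_pv$ contains no non-zero $Q(p)$-fixed vector. Otherwise $\pi$ is \emph{of the first kind}.

\subsection{Domination by planes}
Define a symmetric, $K_p$-invariant kernel on $\PP(p^j)$ by
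$$
 \kappa(w,w')=p^{-2j}\,{\bf 1}_{w\perp w'}+p^{-j}\,{\bf 1}_{w=w'}.
$$
Let $w',w''\in\PP(p^j)$, and let $i\le j$ be maximal such that they agree in $\PP(p^i)$. There are $p^{2j+i}$ vectors modulo $p^j$ orthogonal to both, hence at most $2p^{j+i}$ points. It follows that
\begin{equation}\label{e:kappa}
 \sum_w\kappa(w,w')\le3,\qquad\sum_w\kappa(w,w')\kappa(w,w'')\le5p^{i-3j}.
\end{equation}
Given a linear functional $\Lambda$ on $\pi$, a vector $\xi\in\pi$ and $w\in\PP(p^j)$, let $D_\xi(w)$ be the average of $|\Lambda(k\xi)|^2$ over those $k\in K_p$ with $k[e_4]=w$.

\begin{proposition}\label{p:planes}
Let $\pi$ be of the first kind. There is a family of at most $j+1$ unit vectors $\xi\in\pi$, each fixed by $\Gamma(p^m)$, such that for all $\Lambda$ and all $w\in\PP(p^j)$,
$$
 D_v(w)\le2\sum_\xi\sum_{w'\in\PP(p^j)}\kappa(w,w')D_\xi(w').
$$
\end{proposition}
\begin{proof}
Translating $\Lambda$, we may take $w=[e_4]$. Write $Q=Q(p^j)$.

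\emph{The case $m\ge3$.} Put $r=m-2j$, so that $r\ge j$. In the basis $p^{-r}e_1,e_4,e_2,e_3$, an element of $\K{p^r}$ is an integral block matrix $\begin{bsmallmatrix}A&B\\C&D\end{bsmallmatrix}$ with $B\equiv0$ and $\det A\equiv\det D$ modulo $p^r$. The subgroup $K'$ is cut out by $C\equiv0\bmod p^j$. Indeed, the symplectic relations then force $B\equiv0\bmod p^{r+j}$. Reduction modulo $p^j$ is therefore a homomorphism
$$
 \K{p^r}\longrightarrow M_2(\Z/p^j\Z)\rtimes{\mathcal H},\qquad{\mathcal H}=\{(A,D)\in\GL_2(\Z/p^j\Z)^2:\det A=\det D\},
$$
where ${\mathcal H}$ acts by $C\mapsto DCA^{-1}$, and $K'$ is the preimage of ${\mathcal H}$. For $a,b,c\in\Z_p$, the elements ${}^tu(p^ra,p^rb)$, $u(a,b)$ and $z(c)$ map to the translations by
$$
 \begin{bsmallmatrix}a&0\\b&0\end{bsmallmatrix},\qquad\begin{bsmallmatrix}0&b\\0&-a\end{bsmallmatrix},\qquad0,
$$
respectively. Block diagonal matrices map onto ${\mathcal H}$, so the homomorphism is surjective. Its kernel fixes $v$ and contains $\Gamma(p^m)$.

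Fix a faithful character $\psi$ of $\Z/p^j\Z$. Decompose $v=\sum_Yv_Y$, where $Y\in M_2(\Z/p^j\Z)$ and translation by $C$ acts on $v_Y$ as $\psi({\rm tr}\,{}^tYC)$. The group ${\mathcal H}$ permutes the $v_Y$, and the sum over each orbit is fixed by $K'$. By uniqueness of the newvector, only one orbit occurs. Hence the non-zero $v_Y$ all have the same norm and \emph{the same value of $\det Y$}. Moreover $Y\not\equiv0\bmod p$ on this orbit. Otherwise $v$ would be fixed by the subgroup $C\equiv0\bmod p^{j-1}$, which is conjugate to $\K{p^{m-2}}$.

For a column vector $y$, let $v_y$ be the sum of the $v_Y$ whose first column is $y$. The elements ${}^tu(p^ra,p^rb)$ lie in $Q$ and act on the $v_y$ by distinct characters. So $D_v([e_4])=\sum_yD_{v_y}([e_4])$. The group $\SL_2(\Z_p)$ acting on $E'$ lies in $K'\cap Q$, and it moves every $y$ to exactly one of the vectors $y_i={}^t(0,p^i)$, $0\le i\le j$. The first column of a random element of our orbit is distributed like the image of a random primitive vector under a fixed $Y\not\equiv0\bmod p$. It is thus divisible by $p^i$ with probability at most $p^{-i}$. Putting $v_i=v_{y_i}/\|v_{y_i}\|$ and omitting the indices with $v_{y_i}=0$, we obtain
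\begin{equation}\label{e:dom1}
 D_v([e_4])\le\sum_ip^{-i}D_{v_i}([e_4]).
\end{equation}

If $Y$ has first column $y_i$, then $\det Y=-p^iY_{12}$. The element $s=u(0,b)z(c)$ acts on $v_Y$ by $\psi(bY_{12})$. Since $\det Y$ is constant, $v_i$ is an eigenvector of $s$ whenever $b\in p^i\Z_p$ and $c\in\Z_p$. For such $s$, the average of $|\Lambda(kv_i)|^2$ over $Qs^{-1}$ is again $D_{v_i}([e_4])$. The points $s[e_4]=[e_4+be_2+ce_1]$ number $p^{2j-i}$, and all are orthogonal to $[e_2]$. We thus have $p^{2j-i}$ distinct cosets $Qs^{-1}$ inside $\{k\in K_p:k[e_2]\perp[e_4]\}$. Choose $\sigma\in K_p$ with $\sigma e_2=e_4$ and put $\xi_i=\sigma v_i$. Then
$$
 p^{2j-i}D_{v_i}([e_4])\le\sum_{w'\perp[e_4]}D_{\xi_i}(w').
$$
Together with \eqref{e:dom1}, this proves the assertion.

\emph{The case $m=2$.} For a $Q$-fixed vector $\xi$ and $w=k[e_4]\in\PP(p)$, write $\xi_w=k\xi$. As $\pi$ is not spherical, $\sum_w\xi_w=0$. A plane in $\PP(p)$ has $p^2+p+1$ points, and two planes meet in $p+1$ points. So the operator $\xi\mapsto\sum_{w\perp[e_4]}\xi_w$ on $Q$-fixed vectors has square $p^2$. By hypothesis this space is non-zero. Hence it contains a unit vector $\xi$ such that, for a fixed sign,
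$$
 \sum_{w\perp w'}\xi_w=\pm p\,\xi_{w'}\qquad\text{for all }w'.
$$
There are $p^3$ points not orthogonal to $w'$, and they form one orbit under its stabilizer. It follows that $\langle\xi_w,\xi_{w'}\rangle=\mp p^{-2}$ for each of them. So the $K'$-fixed vector $\sum_{w\in\PP(E')}\xi_w$ has squared norm $(p+1)(1\mp p^{-1})\ge p/2$, and it is a multiple of $v$.

The group $Q$ moves the line $\PP(E')$ through the $p^2$ lines of the plane $[e_4]^\perp$ that miss $[e_4]$. Extending the sum to all lines $l$ in this plane gives
$$
 D_v([e_4])\le\frac2{p^3}\sum_l\Big|\sum_{w\in l}\Lambda(\xi_w)\Big|^2=\frac2{p^3}\bigg(p\sum_{w\perp[e_4]}|\Lambda(\xi_w)|^2+\Big|\sum_{w\perp[e_4]}\Lambda(\xi_w)\Big|^2\bigg).
$$
The last square equals $p^2|\Lambda(\xi)|^2$, and $D_\xi(w)=|\Lambda(\xi_w)|^2$. This is the required inequality.
\end{proof}

\subsection{A restriction estimate for the newvector}
\begin{proposition}\label{p:L3}
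Let $\pi$ be of the second kind. For every linear functional $\Lambda$ on $\pi$,
$$
 \Big(\int_{K_p}|\Lambda(kv)|^3\,dk\Big)^{2/3}\ll p^{7/12}\int_{K_p}|\Lambda(kv)|^2\,dk.
$$
\end{proposition}
\begin{proof}
The integrands factor through $\GSp_4(\F_p)$, so we may assume that $p$ is odd. Let $V$ be the five-dimensional space of trace zero matrices over $\F_p$ that are self-adjoint for the symplectic form. It carries the non-degenerate form defined by $xy+yx=2(x,y)$, and conjugation identifies $\PGSp_4(\F_p)$ with $\SO(V)$. Let $a\in V$ act as $1$ on $E$ and as $-1$ on $E'$. Its stabilizer in $K_p$ is $K'$, so
$$
 K_p/K'\simeq S:=\{x\in V:(x,x)=1\},\qquad|S|=p^4+p^2.
$$
Write $v_x=kv$ for $x=kak^{-1}$, and let $\omega(y)=\langle v_y,v_a\rangle$ be the matrix coefficient of $v$. By Witt's theorem, $\omega$ is real, and it is constant on each set $S_t=\{y\in S:(y,a)=t,\ y\ne\pm a\}$. These sets have size $\asymp p^3$. Put $\|\omega\|^2=\sum_y\omega(y)^2\ge1$. We have $\sum_y\omega(y)=0$, because $\pi$ is not spherical.

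The $p^2$ elements $x\in S$ with $xe_4=e_4$ form a $Q(p)$-stable set, consisting of $a$ and $p^2-1$ points of $S_1$. Since $\pi$ is of the second kind, the corresponding $v_x$ have sum zero. Also $v_{-a}=\pm v_a$ by uniqueness of the newvector. Therefore
\begin{equation}\label{e:cone}
 |\omega|=(p^2-1)^{-1}\qquad\text{on }S_1\cup S_{-1}.
\end{equation}

Uniqueness also gives $\sum_{(y,x)=t}v_y=\theta_tv_x$, where $\theta_t=\sum_{(y,a)=t}\omega(y)$. Applying this twice,
$$
 \theta_t^2=\sum_yn_t(y)\,\omega(y),\qquad n_t(y)=\#\{x\in S:(x,a)=(x,y)=t\}.
$$
If $(y,a)\ne\pm1$, then $n_t(y)$ counts representations by a non-degenerate ternary form, and equals $p^2+O(p)$. It is $O(p^2)$ on $S_{\pm1}$ and $O(p^3)$ at $\pm a$. Subtracting $p^2\sum_y\omega(y)=0$, and using \eqref{e:cone} and $\sum_y|\omega(y)|\ll p^2\|\omega\|$, we get $\theta_t^2\ll p^3\|\omega\|$. Together with \eqref{e:cone}, this gives
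\begin{equation}\label{e:omega}
 \omega(y)\ll p^{-3/2}\|\omega\|^{1/2}\qquad(y\ne\pm a).
\end{equation}
Next, $\sum_tn_t(y)$ is the number of $x\in S$ orthogonal to $a-y$. It equals $p^3+O(p)$ if $(y,a)\ne1$, it equals $p^3+O(p^2)$ on $S_1$, and it equals $|S|$ at $y=a$. In the same way we find $\sum_t\theta_t^2=p^4+O(p^3\|\omega\|)$. But $\sum_t\theta_t^2\ll p^3\|\omega\|^2$ by Cauchy--Schwarz. Hence $\|\omega\|^2\gg p$.

By uniqueness once more, $\sum_y\langle v_x,v_y\rangle v_y=\|\omega\|^2v_x$. So the matrix $\Pi=(\|\omega\|^{-2}\langle v_x,v_y\rangle)_{x,y}$ is an orthogonal projection on $\ell^2(S)$ that fixes the function $f(x)=\Lambda(v_x)$. Write $\Pi=\Pi_0+\Pi_1$, where $\Pi_0$ contains the entries with $y=\pm x$. Then $\|\Pi_0\|_{2\to2}$ and $\|\Pi_0\|_{1\to\infty}$ are $O(p^{-1})$. Also $\|\Pi_1\|_{2\to2}\ll1$, and $\|\Pi_1\|_{1\to\infty}\ll p^{-3/2}\|\omega\|^{-3/2}\ll p^{-9/4}$ by \eqref{e:omega}. The Riesz--Thorin theorem yields
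$$
 \|\Pi\|_{2\to3}^2=\|\Pi\|_{3/2\to3}\ll p^{-3/4}.
$$
Passing from counting measure to probability measure multiplies this by $|S|^{1/3}\asymp p^{4/3}$.
\end{proof}

\section{Matrix coefficients and Hecke operators}\label{s:hecke}
\subsection{Temperedness on Levi subgroups}
Let $P_1$ and $P_2$ be the Klingen and Siegel parabolic subgroups, that is, the stabilizers of $V_{P_1}={\rm span}(e_1)$ and $V_{P_2}={\rm span}(e_1,e_2)$. Let $P=MU$ be either of them. We write $\delta_P$ for its modulus character and $\Xi$ for the Harish-Chandra function of $M$, pulled back to $P$. The next lemma is a variant of the standard argument for uniform decay of matrix coefficients; compare \cite{Oh}.

\begin{lemma}\label{l:temp}
Let $\tau$ be a unitary representation of $P$ with no non-zero $U$-fixed vector. Then $|\langle\tau(h)\xi,\xi'\rangle|\le\Xi(h)\|\xi\|\|\xi'\|$ for all $h\in M$ and all $(M\cap K_p)$-fixed vectors $\xi,\xi'$.
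\end{lemma}
\begin{proof}
By \cite[Thm.~2]{CHH} the bound holds if $\tau|_M$ is tempered. The derived group $\SL_2(\Q_p)$ and the center of $M$ generate a subgroup of finite index, so it suffices to prove temperedness on $\SL_2(\Q_p)$.

Suppose that $P=P_2$, or that $P=P_1$ and the center of $U$ acts trivially. The stabilizer in $\SL_2(\Q_p)$ of a non-trivial character of $U$ is amenable, and the orbits are locally closed. By Mackey theory, the restriction of $\tau$ is a direct integral of representations induced from amenable subgroups. So it is tempered.

It remains to treat a representation of $\SL_2(\Q_p)\ltimes U$, with $P=P_1$, in which the center of $U$ acts by a non-trivial character. By the Stone--von Neumann theorem, its restriction to $\SL_2(\Q_p)$ is the tensor product of a Weil representation and a genuine unitary representation of the metaplectic cover. An irreducible genuine unitary representation is tempered, or a complementary series of exponent less than $1/2$, or an even Weil representation \cite{Ge,Wa}. In all cases its smooth matrix coefficients lie in $L^{4+\eps}$. Products of two such coefficients lie in $L^{2+\eps}$, which implies temperedness by \cite[Thm.~1]{CHH}.
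\end{proof}

\begin{corollary}\label{c:var}
In a unitary representation of $G$ with no non-zero $\Sp_4(\Q_p)$-fixed vector, let $e$ and $e'$ be the projections onto the vectors fixed by $K_p$ and by $z(p^{-j}\Z_p)$. Then $\|ee'e\|\le(j+1)^2p^{-j}$ for all $j\ge0$.
\end{corollary}
\begin{proof}
By the Howe--Moore theorem, Lemma \ref{l:temp} applies to the restriction to $P_1$. A Weyl group element conjugates $z(c)$ into the Levi subgroup. If $|c|_p=p^i\ge1$, the value of $\Xi$ at this conjugate is at most $(2i+1)p^{-i}$. So $\|ee'e\|\le\sum_{i=0}^jp^{i-j}(2i+1)p^{-i}$.
\end{proof}

\subsection{Hecke operators}
From now on the center of $G$ acts trivially. A compact bi-$K_p$-invariant set $\Delta\subset G$ acts on $K_p$-fixed vectors by $[\Delta]=\sum_{hK_p\subset\Delta}h$. Put
$$
 a_{P_2}={\rm diag}(p,p,1,1),\quad a_{P_1}={\rm diag}(p^2,p,p,1),\quad T_1=p^{-3/2}[K_pa_{P_2}K_p],\quad T_2=p^{-2}[K_pa_{P_1}K_p].
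$$
Let $T(p^r)$ be $p^{-3r/2}$ times the operator attached to the set of all integral matrices in $G$ with multiplier in $p^r\Z_p^\times$. These operators are self-adjoint in unitary representations. Let $\lambda_1,\lambda_2,\lambda(p^r)$ be their eigenvalues in an irreducible spherical representation with spinor Satake parameters $\alpha^{\pm1},\beta^{\pm1}$. We recall from \cite{An} that
\begin{gather}
 {\mathcal Q}(t):=\prod_\pm(1-\alpha^{\pm1}t)(1-\beta^{\pm1}t)=1-\lambda_1t+(\lambda_2+1+p^{-2})t^2-\lambda_1t^3+t^4,\label{e:poly}\\
 \sum_{r\ge0}\lambda(p^r)t^r=(1-p^{-1}t^2)/{\mathcal Q}(t).\label{e:series}
\end{gather}

\begin{lemma}\label{l:bounded}
For $\tau$ as in Lemma \ref{l:temp}, the operators $T_1$ and $T_2$ have norm at most $5$ on ${\rm Ind}_P^G\tau$.
\end{lemma}
\begin{proof}
Let $e$ be the projection onto the $P(\Z_p)$-fixed vectors of $\tau$. These are identified with the $K_p$-fixed vectors of ${\rm Ind}_P^G\tau$. Then $[\Delta]$ becomes $\sum_h\delta_P(h)^{1/2}e\tau(h)e$, with coset representatives $h\in P$.

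For our two double cosets we can take $h=kh'$, with $k\in P(\Z_p)$ and $h'$ either diagonal or in $U$. For $T_1$ this is the Bruhat decomposition for Lagrangian subspaces of $\F_p^4$. For $T_2$, the cosets correspond, up to scaling, to the lattices ${\mathfrak l}(w)$ of Lemma \ref{l:Qinv} with $j=1$. Using $P(\Z_p)$ we may assume $w=e_i+pce_{5-i}$ with $c\in\Z_p$. If $e_i\notin V_P$, a transvection in $P(\Z_p)$ makes $c=0$. If $p\mid c$, the lattice is diagonal. If $e_i\in V_P$ and $c$ is a unit, the lattice is the image of $\Z_p^4$ under the transvection $e_{5-i}\mapsto e_{5-i}+(pc)^{-1}e_i$, which lies in $U$.

By Lemma \ref{l:temp}, then, $\|[\Delta]\|\le\sum_h\delta_P(h)^{1/2}\Xi(h)$. This sum is the eigenvalue of $[\Delta]$ for $\alpha=\beta=1$. By \eqref{e:poly}, the normalized eigenvalues there are $4$ and $5-p^{-2}$.
\end{proof}

\begin{lemma}\label{l:rec}
Let $v^\circ$ be a spherical vector in an irreducible spherical representation, and put $\Theta=1+|\lambda_1|+|\lambda_2|$. There are numbers $c_i\ll\Theta^8$ such that
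$$
 v^\circ=\sum_{i=1}^4c_i\,\delta_P(a_P)^{-i/2}\int_{U(\Z_p)}ua_P^i\,v^\circ\,du.
$$
\end{lemma}
\begin{proof}
The operator ${\mathcal U}=\delta_P(a_P)^{-1/2}\int_{U(\Z_p)}ua_P\,du$ acts on the vectors fixed by the parahoric subgroup attached to $P$, and the $i$-th term above is $c_i\,{\mathcal U}^iv^\circ$. Our representation is a subquotient of an unramified principal series. There the parahoric fixed space has dimension $4$, and it maps isomorphically onto the $M(\Z_p)$-fixed part of the normalized Jacquet module, with ${\mathcal U}$ corresponding to $a_P$; see \cite[Sects.~3.3, 4.1, 6.3]{Ca}. So the eigenvalues of ${\mathcal U}$ are $\alpha^{\pm1},\beta^{\pm1}$ if $P=P_2$, and $\alpha^{\pm1}\beta^{\pm1}$ if $P=P_1$. Their product is $1$, and they are $O(\Theta^2)$ by \eqref{e:poly}. Now apply the Cayley--Hamilton theorem.
\end{proof}

\begin{lemma}\label{l:amp}
In every irreducible spherical representation, $\max_{1\le r\le4}|\lambda(p^r)|\gg1$. Moreover, for $r\le4$ we have $T(p^r)^2=\sum_\Delta c_\Delta[\Delta]$ with $O(1)$ terms. Here each $\Delta$ is a double coset of primitive integral matrices with multiplier in $n_\Delta\Z_p^\times$, where $n_\Delta\mid p^8$, and $c_\Delta\ll n_\Delta^{-1}$.
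\end{lemma}
\begin{proof}
If the four eigenvalues were small, \eqref{e:series} would make the coefficient of $t^4$ in ${\mathcal Q}$ small. But it equals $1$.

By \eqref{e:series}, $T(p^r)^2$ is bounded on the tempered spectrum. The Plancherel formula for $\PGSp_4(\Q_p)$ then gives $\sum|c_\Delta|^2\,|\Delta/K_p|\ll1$. If $\Delta$ contains ${\rm diag}(p^{a+b},p^b,p^a,1)$ with $0\le a\le b$, then $|\Delta/K_p|\ge p^{a+3b}\ge p^{2(a+b)}=n_\Delta^2$.
\end{proof}

\section{Non-concentration and equidistribution of mass}\label{s:global}
\subsection{Basic global notations}
Let $\GG=\PGSp_4$ and $K=\prod_pK_p$. We use the same letters for subgroups of $\GSp_4$ and their images in $\GG$. Every point of $X$ is represented by a pair $(g,k)\in\Sp_4(\R)\times K$. For $H\ge1$, let $X_H$ be the set of points having such a representative with operator norm $\|g\|\le H$. We fix a compact neighborhood $B$ of the identity in $\Sp_4(\R)$. In exponents, $c$ and $C$ denote positive absolute constants, small and large respectively, which may change from line to line. Implied constants depend at most on $\eps$.

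A \emph{Hecke form of level $N$} is a smooth unit vector $\phi$ in an irreducible cuspidal automorphic representation of $\GG(\A)$ that is fixed by the principal congruence subgroup $\Gamma(N)\subset K$. In Sects.~\ref{s:cusp} and \ref{s:cells}, $\phi$ is any such form. We write
$$
 \LL=\log(Nt_\phi).
$$
For $L\ge1$, let ${\mathcal P}_L$ be the set of primes $\ell\in[L,2L]$ not dividing $N$. If $L$ is large and $L\ge\LL^{10}$, then $|{\mathcal P}_L|\gg L/\log L$. Let $\Sigma_\ell\subset\GG(\Q_\ell)$ be the image of the integral matrices whose multiplier divides $\ell^8$.

\subsection{Mass near a parabolic subgroup}\label{s:cusp}
\begin{proposition}\label{p:par}
Let $P=MU$ be $P_1$ or $P_2$, and let $L,Y\ge1$. Let $\Omega\subset\GG(\A)$ be measurable, left invariant under $P(\Q)U(\A)$, and right invariant under $K_\ell$ for all $\ell\in{\mathcal P}_L$. Put $\Omega^+=\bigcup_{\ell\in{\mathcal P}_L}\Omega\Sigma_\ell$. Assume that
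\begin{enumerate}
 \item the map $P(\Q)\bs\Omega^+\to X$ is injective;
 \item every point of $P(\Q)\bs\Omega$ has a representative $(g,k)$ with $\|\Ad(g^{-1})|_{{\rm Lie}\,U}\|\le Y$.
\end{enumerate}
Then the image of $\Omega$ in $X$ has $\mu_\phi$-measure $\ll\log(NYt_\phi)\,L^{-c}$.
\end{proposition}
\begin{proof}
We may assume that $L$ is large and $L\ge\log(NYt_\phi)^{10}$, as the bound is trivial otherwise. Let ${\mathcal W}\subset L^2(P(\Q)\bs\GG(\A))$ be the subspace of functions with zero constant term along $U$. By cuspidality and the first assumption, $f={\bf 1}_{\Omega^+}\phi$ lies in ${\mathcal W}$ and $\|f\|\le1$. We have to bound $\|{\bf 1}_\Omega\phi\|$.

For $\ell\in{\mathcal P}_L$, the Iwasawa decomposition gives ${\mathcal W}={\rm Ind}_{P(\Q_\ell)}^{\GG(\Q_\ell)}\tau_\ell$. Here $\tau_\ell$ is the analogous space of functions on $P(\Q)\bs(P(\Q_\ell)\times\GG(\A^\ell))$, formed with left Haar measure, and $h\in P(\Q_\ell)$ acts by $\delta_P(h)^{-1/2}$ times right translation. Since $U(\Q)U(\Q_\ell)$ is dense in $U(\A)$, the representation $\tau_\ell$ has no non-zero $U(\Q_\ell)$-fixed vector.

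Let $\Theta$ be the maximum of $1+|\lambda_1|+|\lambda_2|$ over $\ell\in{\mathcal P}_L$. On $\Omega$ we have $\lambda_i\phi=T_if$. So Lemma \ref{l:bounded} gives
\begin{equation}\label{e:big}
 \|{\bf 1}_\Omega\phi\|\ll\Theta^{-1}.
\end{equation}

Let $E_\ell$ be the projection onto the vectors of $\tau_\ell$ fixed by $a_P^{-1}U(\Z_\ell)a_P$. This group is normalized by $P(\Z_\ell)$, so $E_\ell$ acts on the $K_\ell$-fixed vectors of ${\mathcal W}$. The $E_\ell$ commute with each other. Apply Lemma \ref{l:rec} to $\phi$ at a point of $\Omega$ whose $\ell$-component is in $P(\Q_\ell)$. On the right side we may replace $\phi$ by $f$. The $i$-th term is then $c_i\tau_\ell(a_P^i)$ applied to the average of $f$ over $a_P^{-i}U(\Z_\ell)a_P^i$, and this average has norm at most $\|E_\ell f\|$. Hence
\begin{equation}\label{e:small}
 \|{\bf 1}_\Omega\phi\|\ll\Theta^8\,\|E_\ell f\|\qquad(\ell\in{\mathcal P}_L).
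\end{equation}

We now show that the $E_\ell f$ are small on average. The cosets in $\Sigma_\ell/K_\ell$ have upper triangular representatives with integer entries of size $\ell^{O(1)}$ and multiplier a power of $\ell$. So the second assumption holds for $\Omega^+$, with $YL^C$ in place of $Y$. Let $x=(g,k)$ be such a representative, let $d$ be a product of distinct primes of ${\mathcal P}_L$, and put $E_d=\prod_{\ell\mid d}E_\ell$. The function $u\mapsto(E_df)(ux)$ on $U(\Q)\bs U(\A)$ is the average of $u\mapsto\phi(ux)$ under right translation by $\prod_{\ell\mid d}a_P^{-1}U(\Z_\ell)a_P$. It is thus a function of mean zero on a quotient $\Gamma'\bs U(\R)$, where $\Gamma'$ contains $\exp(Nd^{-1}{\mathcal X})$ for each standard root vector ${\mathcal X}$ of $U$. Averaging successively over the segments $\exp(t{\mathcal X})$, $0\le t\le N/d$, starting with the center, turns this function into $0$. Its norm is therefore $\ll N/d$ times the norms of its derivatives along the ${\mathcal X}$. These derivatives are averages of derivatives of $\phi$ along $\Ad(g^{-1}){\mathcal X}$. Integrating over the $U(\A)$-orbits in $P(\Q)\bs\Omega^+$, we get
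$$
 \|E_df\|\ll NYL^Ct_\phi/d.
$$
For an integer $r\ge1$, commutativity gives the operator inequality $\sum_\ell E_\ell\le r+|{\mathcal P}_L|\sum_dE_d$, where $d$ has exactly $r$ prime factors. Since $\sum_dd^{-2}\le(2/L)^r$, a suitable $r\asymp\log(NYLt_\phi)$ gives
$$
 \sum_{\ell\in{\mathcal P}_L}\|E_\ell f\|^2\ll\log(NYLt_\phi).
$$
So $\|E_\ell f\|^2\ll L^{-1/2}$ for some $\ell$. By \eqref{e:big} and \eqref{e:small}, $\|{\bf 1}_\Omega\phi\|^2\ll\min(\Theta^{-2},\Theta^{16}L^{-1/2})\le L^{-1/18}$.
\end{proof}

\begin{corollary}\label{c:cusp}
We have $\mu_\phi(X\smallsetminus X_H)\ll\LL H^{-c}$.
\end{corollary}
\begin{proof}
Let $\alpha_P$ be the absolute value of the simple root occurring in $U$, viewed as a function on $\GG(\A)$ by the Iwasawa decomposition. Put $h_P(g)=\inf_{\gamma\in P(\Q)}\alpha_P(\gamma g)$. This function is left $P(\Q)U(\A)$-invariant and right $K$-invariant. Right translation by $\Sigma_\ell$ changes it by a factor of at most $\ell^C$.

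Let ${\mathfrak S}$ be a sufficiently large Siegel set. By reduction theory \cite[\S12]{Bo}, $h_P\asymp\alpha_P$ on ${\mathfrak S}$, and for a large constant $T_0$ the set $\{h_P\ge T_0\}$ is contained in $P(\Q){\mathfrak S}$ and injects into $X$ modulo $P(\Q)$. So Proposition \ref{p:par} applies to $\Omega=\{h_P\ge T\}$ for large $T$, with $Y\ll1$ and $L$ a small power of $T$. Finally, a point outside $X_H$ is represented by an element of ${\mathfrak S}$ with $\max(\alpha_{P_1},\alpha_{P_2})\gg H^{2/3}$.
\end{proof}

\subsection{Mass on a ball in a Klingen congruence cover}\label{s:cells}
For $g\in\Sp_4(\R)$ and $w\in\PP(d)$, let $K_w=\{k\in K:k[e_4]=w\}$, and let ${\mathcal B}(g,w)$ be the image of $gB\times K_w$ in $X$.

\begin{proposition}\label{p:cell}
If $d\mid N$, $w\in\PP(d)$ and $\|g\|\le H$, then $\mu_\phi({\mathcal B}(g,w))\ll\LL H^Cd^{-c}$.
\end{proposition}
\begin{proof}
We may assume that $d$ is large. We first attach a rational subspace $W$ to $w$. Let $d_1$ be the least positive integer with $d\mid d_1^4$. The lattice ${\mathfrak a}=\{x\in\Z^4:\langle x,w\rangle\equiv0\bmod d_1\}$ has index $d_1\ge d^{1/4}$, so its vectors of length at most $d^{1/20}$ do not span $\Q^4$. Let $A$ be a large absolute constant; the exponents $C$ in this proof do not depend on it. Consider the spans of the vectors of ${\mathfrak a}$ of length at most $d^{A^{-i}/20}$, for $0\le i\le4$. Two consecutive spans agree. Thus there are a number $R$ with $d^{A^{-4}/20}\le R\le d$ and a subspace $W\ne0$ of $\Q^4$ such that the vectors of ${\mathfrak a}$ of length at most $R$, and those of length at most $R^A$, both span $W^\perp$. We may assume $R\ge\max(H,\LL^{10})$, as the assertion is trivial otherwise.

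Choose a basis of $W^\perp$ among the vectors of ${\mathfrak a}$ of length at most $R$. It generates a subgroup of index $t\le R^3$ in $W^\perp\cap\Z^4$. Put $d_2=d_1/(d_1,t)$. We record three properties.
\begin{enumerate}
 \item[(a)] An integer matrix of norm at most $R^A$ that kills $w$ modulo $d_1$ kills $W$. Indeed, its rows are the linear forms $\langle x,\cdot\rangle$ for vectors $x\in{\mathfrak a}$ of length at most $R^A$.
 \item[(b)] Modulo $d_2$, the point $w$ lies in $W\cap\Z^4$, since it is orthogonal to $W^\perp\cap\Z^4$.
 \item[(c)] An integer matrix $\gamma$ of norm at most $R^{A-4}$ that has $w$ as an eigenvector modulo $d_2$ preserves $W$. Indeed, let $\gamma^*$ be its symplectic adjoint and $x$ one of our basis vectors. Then $t\gamma^*x$ lies in ${\mathfrak a}$ and has length at most $R^A$, so it lies in $W^\perp$.
\end{enumerate}

\emph{Case 1: $W$ is totally isotropic.} The lattice $W\cap\Z^4$ has covolume at most $R^3$. Completing a reduced basis to a symplectic basis gives $\gamma_0\in\Sp_4(\Z)$ of norm at most $R^C$ with $\gamma_0W=V_P$, where $P=P_{\dim W}$. Replace $(g,w)$ by $(\gamma_0g,\gamma_0w)$, which does not change ${\mathcal B}(g,w)$. Let $\bar w$ be the image of $w$ in $\PP(d_2)$. Now $\|g\|\le R^C$, and by (c) every integer matrix of norm at most $R^{A/2}$ fixing $\bar w$ preserves $V_P$.

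Take $L=R$ and $\Omega=P(\Q)U(\A)(gB\times K_{\bar w})$. The group $U$ fixes $V_P$ pointwise, so $U(\hat\Z)K_{\bar w}=K_{\bar w}$ by (b). Hence each point of $P(\Q)\bs\Omega$ has a representative $(g_1,k_1)$ with $\|g_1\|\le R^C$ and $k_1\in K_{\bar w}$. Suppose that $\gamma(g_1,k_1)h_1=(g_2,k_2)h_2$ for two such representatives, with $\gamma\in\GG(\Q)$ and $h_i\in\Sigma_{\ell_i}$. The finite places show that $\gamma$ is represented by an integer matrix that fixes $\bar w$ and has multiplier dividing $(\ell_1\ell_2)^8$. The real place shows that this matrix has norm at most $R^C$. So $\gamma\in P(\Q)$. Thus Proposition \ref{p:par} applies with $Y=R^C$. The image of $\Omega$ contains ${\mathcal B}(g,w)$, and the assertion follows.

\emph{Case 2: $W$ is not totally isotropic.} Let ${\mathcal G}$ be the set of integer matrices in $\GSp_4(\Q)$ of norm at most $R^7$ that have $w$ as an eigenvector modulo $d$. We claim that, for $Z^2\ge n\ge1$,
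\begin{equation}\label{e:count}
 \#\{\gamma\in{\mathcal G}:\gamma\text{ has multiplier }n,\ \|\gamma\|\le Z\}\ll Z^{2+\eps}.
\end{equation}

Let ${\mathcal A}$ be the $\Q$-algebra generated by ${\mathcal G}$. It is spanned by products of at most $16$ elements of ${\mathcal G}$. It is stable under $*$, because $\gamma^*$ is a multiple of $\gamma^{-1}$. The eigenvalue at $w$ defines a ring homomorphism $\chi:\Z[{\mathcal G}]\to\Z/d\Z$. The ideal of ${\mathcal A}$ generated by commutators is spanned by elements of $\ker\chi$ of norm at most $R^C$. The radical of ${\mathcal A}$ is the kernel of the trace form. By Cramer's rule it is spanned by elements $x\in\Z[{\mathcal G}]$ of norm at most $R^C$. These satisfy $x^4=0$, whence $\chi(x)\equiv0\bmod d_1$. By (a), both ideals kill $W$. So ${\mathcal A}$, which preserves $W$ by (c), acts on it through a commutative semisimple quotient. Let $W'$ be an ${\mathcal A}$-stable complement to $W\cap W^\perp$ in $W$. It is non-degenerate, of dimension $2$ or $4$.

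If $\dim W'=4$, then ${\mathcal A}\otimes\C$ is a product of at most four copies of $\C$, which $*$ permutes. The equation $\gamma\gamma^*=n$ defines in it a variety of dimension at most $2$ and bounded degree. Such a variety contains $O(Z^2)$ integer matrices of norm at most $Z$.

If $\dim W'=2$, write $\gamma=(\gamma',\gamma'')$ on $W'\oplus W'^\perp$, so that $\det\gamma'=\det\gamma''=n$. The element $\gamma'$ lies in a fixed algebra isomorphic to $\Q$, $\Q\times\Q$ or a quadratic field. Its eigenvalues are algebraic integers of absolute value at most $Z$ with product $n$. Counting ideals and units leaves $O(Z^\eps)$ choices for $\gamma'$, uniformly in the field. Given $\gamma'$, the matrix $\gamma$ lies in a rational affine space of dimension $4$, on which four of its entries are coordinates. There $\det\gamma''=n$ is a quadratic equation whose quadratic part has rank $4$. By \cite[Thm.~1.11]{BG}, an irreducible quadratic polynomial over $\Q$ in $\nu$ variables, with quadratic part of rank at least $2$, has $O_{\nu,\eps}(Z^{\nu-2+\eps})$ integer zeros of size at most $Z$, uniformly in its coefficients. This proves \eqref{e:count}.

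Now take $L=R$, write ${\mathcal B}={\mathcal B}(g,w)$, and put $f={\bf 1}_{\mathcal B}\phi$. Let $n\le(2L)^8$ be composed of primes in ${\mathcal P}_L$, and let $\Delta$ be a union of double cosets, at these primes, of integral matrices with multiplier $n$ up to units. For $x\in{\mathcal B}$, each coset $h\prod_\ell K_\ell\subset\Delta$ with $xh\in{\mathcal B}$ gives an integer similitude that fixes $w$, has multiplier $n$, and has norm $\ll H^2\sqrt n\ll R^6$. Distinct cosets give distinct matrices. By \eqref{e:count} and Schur's test,
\begin{equation}\label{e:schur}
 |\langle[\Delta]f,f\rangle|\ll H^5n^{1+\eps}\|f\|^2.
\end{equation}
By Lemma \ref{l:amp} there are $r\in\{1,2,3,4\}$ and $\sigma_\ell\in\{0,\pm1\}$ such that $T=\sum_{\ell\in{\mathcal P}_L}\sigma_\ell T(\ell^r)$ has eigenvalue $\gg L^{1-\eps}$ on $\phi$. Since $\langle f,\phi\rangle=\|f\|^2$,
$$
 L^{2-2\eps}\|f\|^4\ll|\langle Tf,\phi\rangle|^2\le\langle T^2f,f\rangle.
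$$
A term of $T^2$ with $\ell\ne\ell'$ is a multiple $\sigma_\ell\sigma_{\ell'}n^{-3/2}[\Delta]$, where $n=(\ell\ell')^r\ge L^2$. By \eqref{e:schur} it contributes $\ll H^5L^{-1+\eps}\|f\|^2$. A term with $\ell=\ell'$ contributes $\ll H^5L^\eps\|f\|^2$, by Lemma \ref{l:amp} and \eqref{e:schur}. Hence $\mu_\phi({\mathcal B})=\|f\|^2\ll H^5R^{-1+\eps}$.
\end{proof}

\subsection{Equidistribution of newforms}
Now let $\phi$ be a paramodular newform of level $N=\prod p^{m_p}$. Let $\Psi$ be a smooth function on $X_1$ with mean zero and $\|\Psi\|_{C^6}\le1$. For $n\ge1$ let $\Psi_n(x)$ be the average of $\Psi(xz(b))$ over $b\in n^{-1}\hat\Z$. For every monomial ${\mathcal D}$ of order at most $6$ in our basis of the Lie algebra,
\begin{equation}\label{e:var}
 \|{\mathcal D}\Psi_n\|_2^2\ll n^{-1+\eps}.
\end{equation}
Indeed, ${\mathcal D}\Psi$ is $K$-invariant with mean zero, so it is orthogonal to all one-dimensional subrepresentations of $L^2(X)$. By strong approximation, their orthogonal complement has no non-zero $\Sp_4(\Q_p)$-fixed vector for any $p$. We may therefore multiply the bounds of Corollary \ref{c:var} over $p\mid n$.

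If $\|g\|\le H$, the map $gB\times K\to X$ has fibers of size $\ll H^C$, and the same holds for a fixed neighborhood of $B$. Since $\dim\Sp_4(\R)=10$, the Sobolev inequality gives, for smooth $\Phi$ on $X$,
\begin{equation}\label{e:sob}
 \int_K\sup_{b\in B}|\Phi(gb,k)|^2\,dk\ll H^C\sum_{\mathcal D}\|{\mathcal D}\Phi\|_2^2.
\end{equation}

For $m_p\ge2$ let $j_p$ be as in \eqref{e:shift}, and put
$$
 q=\prod_{\pi_p\text{ of the first kind}}p^{j_p},\qquad s=\prod_{\pi_p\text{ of the second kind}}p.
$$

\begin{proposition}\label{p:q}
We have $\mu_\phi(\Psi)\ll\LL q^{-c}$.
\end{proposition}
\begin{proof}
Let $\eta\in\GG(\A)$ have component $\eta_{j_p}$ at $p\mid q$ and $1$ elsewhere. Put $\phi'(x)=\phi(x\eta)$ and $\Phi(x)=\Psi_q(x\eta)$. Since $\phi$ is fixed by $z(N^{-1}\hat\Z)$, we have $\mu_\phi(\Psi)=\mu_\phi(\Psi_q)=\mu_{\phi'}(\Phi)$. By Lemma \ref{l:Qinv}, $\Phi$ is right invariant under the stabilizer in $K$ of $[e_4]\in\PP(q)$. So for $w\in\PP(q)$ we may write $\Phi(x;w)=\Phi(xk)$ with any $k\in K_w$.

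Let $\kappa$ be the product over $p\mid q$ of the local kernels. In $\int_X|\phi'|^2|\Phi|$ we average $|\phi'|^2$ over $\prod_{p\mid q}Q(p^{j_p})$. We then apply Proposition \ref{p:planes} at each $p\mid q$ in turn, taking for $\Lambda$ evaluation at a point of $X$, with the other local components held fixed. By the symmetry and invariance of $\kappa$, a change of variables gives
\begin{equation}\label{e:reduce}
 |\mu_\phi(\Psi)|\ll q^\eps\int_X|\xi(x)|^2\sum_{w\in\PP(q)}\kappa(w,[e_4])\,|\Phi(x;w)|\,dx
\end{equation}
for some Hecke form $\xi$ of level $N$. It has the same archimedean component as $\phi$, so $t_\xi=t_\phi$.

By \eqref{e:kappa} and Corollary \ref{c:cusp}, the complement of $X_H$ contributes $\ll\LL q^\eps H^{-c}$. We cover $X_H$ by the images of $O(H^C)$ sets $gB\times K$ with $\|g\|\le H$. For one of these, put
$$
 \Phi^*(w)=\sup_{b\in B}|\Phi((gb,1);w)|,\qquad\rho(w')=\int_{gB\times K_{w'}}|\xi|^2.
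$$
Its contribution to the integral in \eqref{e:reduce} is at most
\begin{equation}\label{e:bil}
 \sum_{w\in\PP(q)}\Phi^*(w)\sum_{w'\in\PP(q)}\kappa(w,w')\rho(w').
\end{equation}
By \eqref{e:var} and \eqref{e:sob},
$$
 \sum_w\Phi^*(w)^2\ll|\PP(q)|\,H^Cq^{-1+\eps}\ll H^Cq^{2+\eps}.
$$
The sum of all $\rho(w')$ is $\ll H^C$. For $d\mid q$, the sum of $\rho(w')$ over a fiber of $\PP(q)\to\PP(d)$ is $\ll\LL H^Cd^{-c}$, by Proposition \ref{p:cell}. So \eqref{e:kappa} gives
$$
 \sum_w\Big(\sum_{w'}\kappa(w,w')\rho(w')\Big)^2\ll q^{-3+\eps}\sum_{d\mid q}d\sum_{w'\equiv w''\bmod d}\rho(w')\rho(w'')\ll\LL H^Cq^{-2-c}.
$$
By Cauchy--Schwarz, \eqref{e:bil} is $\ll\LL H^Cq^{-c}$. Altogether $\mu_\phi(\Psi)\ll\LL q^\eps(H^{-c}+H^Cq^{-c})$, and we take $H$ to be a small power of $q$.
\end{proof}

\begin{proposition}\label{p:s}
We have $\mu_\phi(\Psi)\ll\LL s^{-c}$.
\end{proposition}
\begin{proof}
Let $\eta$ now have component $\eta_1$ at $p\mid s$ and $1$ elsewhere, and put $\phi'(x)=\phi(x\eta)$. Let $\Phi$ be the average of $x\mapsto\Psi(x\eta)$ under right translation by the groups $K'\subset K_p$ of \eqref{e:shift}, for $p\mid s$. Then $\mu_\phi(\Psi)=\mu_{\phi'}(\Phi)$ and $|\Phi|\le1$. Since $\K{p^2}$ contains $z(p^{-2}\Z_p)$, we have $\|{\mathcal D}\Phi\|_2\le\|{\mathcal D}\Psi_{s^2}\|_2$.

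Put $K_{(s)}=\prod_{p\mid s}K_p$. The function $\Phi$ is $K_p$-invariant for $p\nmid s$. So, for $x\in X_H$, \eqref{e:var} and \eqref{e:sob} give
$$
 \int_{K_{(s)}}|\Phi(xk)|^3\,dk\le\int_K|\Phi(xk)|^2\,dk\ll H^Cs^{-2+\eps}.
$$
Applying Proposition \ref{p:L3} at each $p\mid s$, and using Minkowski's inequality to exchange the norms, we also have
$$
 \Big(\int_{K_{(s)}}|\phi'(xk)|^3\,dk\Big)^{2/3}\ll s^{7/12+\eps}\int_{K_{(s)}}|\phi'(xk)|^2\,dk.
$$
Now use H\"older's inequality on $K_{(s)}$ and integrate over the $K$-invariant set $X_H$. As $\frac7{12}-\frac23=-\frac1{12}$, this set contributes $\ll H^Cs^{-1/12+\eps}$ to $\mu_{\phi'}(\Phi)$. Its complement contributes $\ll\LL H^{-c}$, by Corollary \ref{c:cusp} applied to the Hecke form $\phi'$ of level $N$. We take $H$ to be a small power of $s$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t:main}.} Subtracting a constant and rescaling, we may assume that $\Psi$ has mean zero and $\|\Psi\|_{C^6}\le1$. We have $\max(1,\lfloor m/3\rfloor)\ge(m-1)/4$ for all $m\ge2$. Hence $qs\ge(N/N_0)^{1/4}$, and $\max(q,s)\ge(N/N_0)^{1/8}$. The theorem follows from Propositions \ref{p:q} and \ref{p:s}.\qed

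\vspace{2ex}
\noindent\emph{Proof of Corollary \ref{c:siegel}.} Let $\phi$ be the normalized adelization of $F$. By strong approximation, the quotient in the statement equals $\mu_\phi(\Psi)$. The Casimir operators of $\Sp_4(\R)$ and of its maximal compact subgroup act on $\phi$ by scalars of size $O(k^2)$, so $t_\phi\ll k$. Theorem \ref{t:main} gives the limit for smooth, compactly supported $\Psi$. All the measures involved, including the limit, are probability measures, so the convergence extends to bounded continuous $\Psi$.\qed

\end{document}
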